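\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title[Generic instability of elliptic equilibria]{Baire generic instability of non-resonant\\ elliptic equilibria in H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider Hamiltonians of H\"older class $C^r$, with $r$ large, having an elliptic equilibrium and $d\ge3$ degrees of freedom. Fix an indefinite quadratic part with badly approximable frequency vector. We prove that, among the Hamiltonians with definite torsion, those for which the equilibrium is Lyapunov unstable form a residual set. This establishes Arnold's conjecture on elliptic equilibria for this class, with genericity understood in the sense of Baire.
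\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An elliptic equilibrium of a Hamiltonian system is Lyapunov stable if the quadratic part of the Hamiltonian is definite. With two degrees of freedom it is in general stable in the indefinite case too, since KAM tori separate the energy levels. With more degrees of freedom and an indefinite quadratic part, neither obstruction to escape is present.

\smallskip
\noindent{\bf Conjecture} (Arnold \cite[\S1.8]{Ar}, see also \cite{BFN}): {\it For a generic Hamiltonian with at least three degrees of freedom, an elliptic equilibrium with indefinite quadratic part is Lyapunov unstable.}
\smallskip

For non-resonant equilibria, the known results are examples and density theorems. Smooth examples are due to Douady and Le Calvez \cite{DL,Do}, and analytic ones to Fayad \cite{Fay}. Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved density results for analytic Hamiltonians with at least five degrees of freedom. Genericity was obtained by Kaloshin, Mather and Valdinoci \cite{KMV} for {\it resonant} elliptic points of four-dimensional maps with convex normal form, on the basis of a theorem announced by Mather. Guardia and Kaloshin \cite{GK} proved instability of KAM tori for a dense, non-generic class of perturbations, and listed the instability of typical non-resonant elliptic points as an open problem. To our knowledge, Baire genericity of instability was not known for any non-resonant frequency vector in a class of high smoothness with $d\ge3$.

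There is a real gap between density and genericity, because the distance to which orbits escape may shrink to zero along a dense set of examples. To prove genericity one must find open sets of Hamiltonians in which orbits can be led from arbitrarily small neighborhoods of the equilibrium to one fixed distance. Such orbits cross strong double resonances at every scale. The diffusion theorems of \cite{Ch,KZ} do not apply to all these scales at once, since their thresholds depend on the shape of the perturbation.

\subsection{Statement of the main result}
Let $d=n+1\ge3$. On $\R^{2d}=\mathbb{C}^d\ni z=(z_0,\dots,z_n)$ we use the actions $\tilde I=(I_0,I)=(I_0,\dots,I_n)$, $I_i=\pi|z_i|^2$, and the conjugate angles $\theta=(\theta_0,x)\in\T^d=\R^d/\Z^d$. A vector $\omega\in\R^d$ is {\it badly approximable} if
$$
\inf_{k\in\Z^d\setminus\{0\}}|k|^{d-1}|k\cdot\omega|>0 .
$$
Such vectors are dense. Any basis of a real number field of degree $d$ is an example.

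Let $r\notin\Z$ and let $B$ be a closed ball centered at the origin. As usual, $C^r(B)$ is the Banach space of functions whose derivatives of order $[r]$ are H\"older continuous with exponent $r-[r]$. Let
$$
\mathfrak{H}^r_\omega=\{H\in C^r(B):\ H=\omega\cdot\tilde I+O(|z|^3)\}.
$$
For non-resonant $\omega$, each such $H$ has a Birkhoff normal form $\omega\cdot\tilde I+\frac12\langle \tilde Q\tilde I,\tilde I\rangle+\cdots$. We say that $H$ has {\it definite torsion} if the restriction of $\tilde Q$ to $\omega^\perp$ is positive or negative definite. These Hamiltonians form a non-empty open set $\mathfrak{D}^r_\omega\subset\mathfrak{H}^r_\omega$.

\begin{theo}\label{main}
Let $d\ge3$, $r>110d$, $r\notin\Z$, and let $\omega\in\R^d$ be badly approximable, with components of both signs. Then the Hamiltonians for which the origin is Lyapunov unstable form a residual subset of $\mathfrak{D}^r_\omega$.

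More precisely, every non-empty open subset of $\mathfrak{D}^r_\omega$ contains a ball $\mathfrak{B}$ for which there is $\varrho>0$ with the following property. For $H$ in a dense $G_\delta$ subset of $\mathfrak{B}$, every neighborhood of the origin contains a point whose forward orbit reaches $\{|z|>\varrho\}$.
\end{theo}

We have not tried to optimize the bound on $r$. The theorem does not cover indefinite torsion, other frequency vectors, or the $C^\infty$ and analytic topologies, the last of which is the setting of Arnold's formulation. The proof uses the fact that a function in a H\"older space may have the largest size allowed by its norm at all scales simultaneously.

\subsection{Facts from Mather theory}
We use two kinds of Tonelli Lagrangians $L$ on a torus. The first kind is autonomous. The second kind is time-periodic; then the torus is $\T^d$, the coordinate $\theta_0$ is the time, and all curves satisfy $\dot\theta_0=1$. A cohomology class is a constant covector $c$. In the time-periodic case $c\in\R^d$, and a prime denotes the last $n$ components of a vector or covector. The facts below can be found in \cite{Be,Fa,Ma2}. They also hold on finite covers.

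The number $\alpha(c)$ is the least constant for which
$$
A_c(\gamma)=\int\big(L-c\cdot\dot\gamma+\alpha(c)\big)dt
$$
is non-negative on all closed curves. The function $\alpha$ is convex, and its subgradients at $c$ are the rotation vectors of the $c$-minimal measures. Let $\Phi_c(x,y)$ be the infimum of $A_c$ over all curves from $x$ to $y$. A curve defined on $\R$ is {\it semi-static} if each of its arcs realizes $\Phi_c$. The union of these curves is the Ma\~n\'e set $\mathcal{N}$, which is compact.

A backward weak KAM solution is a Lipschitz function $u$ with $u(y)-u(x)\le\Phi_c(x,y)$, such that each point is the end of a {\it calibrated} half-line, along which the action equals the increment of $u$. Forward solutions are defined likewise. Both kinds exist, so $A_c$ is bounded below. Each semi-static curve is calibrated by some backward solution, and orbits in the support of a minimal measure are calibrated by all of them.

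The Peierls barrier $h^\infty(x,y)$ is the lower limit of the least action from $x$ to $y$ as the duration tends to infinity. It is Lipschitz and satisfies the triangle inequality. The Aubry set $\mathcal{A}=\{x:h^\infty(x,x)=0\}$ is divided into static classes by the relation $h^\infty(x,y)+h^\infty(y,x)=0$. Orbits of bounded action accumulate on $\mathcal{A}$. Exactly one semi-static curve passes through each point of $\mathcal{A}$, and it stays in one static class. Finally,
\begin{gather}
h^\infty(x,y)=\min_{a\in\mathcal{A}}\big(h^\infty(x,a)+h^\infty(a,y)\big),\label{rep}\\
a,b\in\mathcal{A},\quad h^\infty(a,x)+h^\infty(x,b)=h^\infty(a,b)\quad\Longrightarrow\quad x\in\mathcal{N}.\label{mane}
\end{gather}

\begin{defi}
A class $c$ is {\rm locked} by a primitive integer covector $k$ if $\alpha(c+tk)$ is constant for small $|t|$.

On $\T^m$, a class $c$ has {\rm finite complexity} if there is $J$ with the following property. For every family $\mathfrak{F}$ of curves that are semi-static on the cover $\R^m/2\Z^m$, and every $s>0$, one can choose at most $J$ curves in $\mathfrak{F}$ whose $s$-neighborhood in $\T^m$ contains the projections of all curves of $\mathfrak{F}$.
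\end{defi}

\subsection{Outline of the proof}
Near the equilibrium, the flow on part of the zero energy level is a time-periodic Tonelli system. We move its cohomology class along a polygonal path of resonances that converges to the equilibrium. Paths of this kind were used near KAM tori in \cite{GK}.

Section 2 provides two ways to change the class. The first is Arnold's mechanism, in the variational form of Cheng and Yan \cite{CY} and Bernard \cite{Be}. The second follows a level curve of $\alpha$ along which the Ma\~n\'e set has a hole. It is the cohomology equivalence of Mather \cite{Ma2} and of Li and Cheng \cite{LC}. Its use for going around a double resonance is due to Cheng \cite{Ch}, whose space-step Lagrangian we also use. We prove both statements because we need to know where the connecting orbits lie.

Section 3 studies the mechanical system that models a double resonance. Section 4 shows that the resonance can be crossed under conditions that survive $C^0$-small changes of the Lagrangian. No invariant cylinders are needed, and the maxima of the potential may be degenerate. For this reason the conditions can be imposed on an entire finite-dimensional family of potentials, with a uniform margin. In Section 5 we use this to construct a single small perturbation that imposes them at all scales, for a whole ball of Hamiltonians. Appendix A contains the normal form. Appendix B shows that, after a small random perturbation, all classes have finite complexity.

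\section{Local connecting orbits}

In this section $h(I)+P(\theta,I)$ is a time-periodic Tonelli Hamiltonian with Lagrangian $L$. We assume that the Hessian of $h$ and its inverse are bounded, and that
$$
|P|\le\mu,\qquad|\partial_\theta P|\le\mu,\qquad|\partial_IP|\le\sqrt\mu
$$
for a small $\mu$. Let $\tau=[\mu^{-1/2}]$, $X=\R^d/2\Z^d$ and $X_0=\{\theta_0=0\}\subset X$.

\begin{lem}\label{loc}
Consider an orbit segment of duration $\tau$. Suppose its action for $L-c$ exceeds by at most $1/\tau$ the least action among curves in $X$ with the same end points and duration. Then $|I-c'|\le C_1\sqrt\mu$ along the segment, where $C_1$ depends only on $d$ and the bounds for the Hessian.
\end{lem}
\begin{proof}
Up to an additive constant and an error $\mu$, the function $L-c$ is comparable to $|\dot x-\nabla h(c')|^2$. The end points can be joined in $X$ with a constant velocity $\nabla h(c')+O(1/\tau)$. Hence the mean of $|\dot x-\nabla h(c')|^2$ on the segment is $O(\mu)$, and $|I-c'|=O(\sqrt\mu)$ at some time. It remains to note that $|\dot I|\le\mu$.
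\end{proof}

Fix open sets $\Omega_0\subset\R^n$ and $\mathcal{W}\subset\T^n\times\R^n$ with the following property: an orbit that starts in $\mathcal{W}$ at time $0$ and keeps its action in $\Omega_0$ up to a positive integer time is in $\mathcal{W}$ at that time. We only consider classes $c$ for which the ball of radius $2C_1\sqrt\mu$ about $c'$ lies in $\Omega_0$.

For $u\in C(\T^n)$, let $\mathcal{G}(u,c)$ be the set of points $(x,c'+\xi)$ such that a smooth function with differential $\xi$ at $x$ touches $u$ from below at $x$. This set is non-empty. We say that $c$ is {\it reached} if $\mathcal{G}(u,c)$ is relatively compact in $\mathcal{W}$ for some $u$. This depends only on $c'$.

We shall use the first variation in the following form. Suppose that a curve minimizes $u(\text{initial point})+\int(L-c)$ with free initial point. Then it starts from $\mathcal{G}(u,c)$. If $u^+$ is the minimum as a function of the end point, then each point of $\mathcal{G}(u^+,c)$ is the final state of a minimizer.

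\subsection{Connecting orbits at a locked class}
Let $\mathcal{A}_0\subset\mathcal{N}_0$ denote the intersections with $X_0$ of the Aubry and Ma\~n\'e sets of $X$.

\begin{lem}\label{finite}
If $c$ has finite complexity, then its Aubry set contains finitely many minimal invariant sets, and there are finitely many static classes in $X$. Moreover, $\mathcal{N}_0$ has finitely many points outside each neighborhood of $\mathcal{A}_0$. The first assertion holds for autonomous Lagrangians as well.
\end{lem}
\begin{proof}
Distinct minimal sets have disjoint compact projections to the torus. Taking one curve from each, we see that there are at most $J$ of them. Thus there are finitely many in $X$, and each static class contains one.

Arcs of duration at least $2$ that start and end close to a point outside $\mathcal{A}_0$ have action bounded below by a positive number. Since semi-static arcs have bounded action, a semi-static curve visits a given compact subset of $X_0\setminus\mathcal{A}_0$ a bounded number of times. Now let $\mathfrak{F}$ be the family of all semi-static curves. The deck translates of the $J$ chosen curves are again semi-static. Therefore the part of $\mathcal{N}_0$ outside a neighborhood of $\mathcal{A}_0$ is covered by a bounded number of balls of radius $O(s)$, for every $s$.
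\end{proof}

\begin{pro}\label{typeh}
Let $c$ be locked and of finite complexity. For all $c_1,c_2$ close enough to $c$, if $c_1$ is reached then so is $c_2$.
\end{pro}
\begin{proof}
Suppose that $\alpha$ is constant on $c+[-\beta,\beta]k$. A closed curve in $\T^d$ with homology class $g$ then has action at least $\beta|k\cdot g|$. So $x$ and $x+g$ are not in the same static class of $X$ when $k\cdot g$ is odd. Hence there are static classes $\mathcal{A}^1,\dots,\mathcal{A}^q$ with $2\le q<\infty$. Choose $a_i\in\mathcal{A}^i\cap X_0$ and write $h_{il}=h^\infty(a_i,a_l)$.

For $u\in C(X_0)$ put $v=\min_x(u(x)+h^\infty(x,\cdot))$. By (\ref{rep}), $v=\min_l(v(a_l)+h^\infty(a_l,\cdot))$. The sum of the $h_{il}$ along any cycle of two or more distinct indices is positive. Hence there is $b_0>0$, independent of $u$, such that some index $i$ satisfies $v(a_i)\le v(a_l)+h_{li}-b_0$ for all $l\ne i$. It follows that
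\begin{equation}\label{source}
v=v(a_i)+h^\infty(a_i,\cdot)
\end{equation}
on a neighborhood $O_i$ of $\mathcal{A}^i$ that does not depend on $u$.

The relation $h_{il}+h_{lj}=h_{ij}$ defines a partial order $l\preceq j$ with least element $i$. Choose $j$ minimal among the indices different from $i$. The set
$$
\{x\in X:\ h^\infty(a_i,x)+h^\infty(x,a_j)=h_{ij}\}
$$
is a union of semi-static curves. It contains a continuum joining $\mathcal{A}^i$ to $\mathcal{A}^j$, namely a limit of minimizing curves. Therefore it contains a point $x_0\in O_i\cap(\mathcal{N}_0\setminus\mathcal{A}_0)$. For $l\ne j$ we have
$$
h^\infty(x_0,a_l)+h_{lj}>h^\infty(x_0,a_j).
$$
Indeed, equality would give $l\preceq j$, hence $l=i$, and then $x_0\in\mathcal{A}^i$.

Consequently we can choose a small closed ball $G\subset O_i\cap X_0$ about $x_0$, and a small closed neighborhood $G'$ of $\mathcal{A}^j\cap X_0$ in $X_0$, such that
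\begin{equation}\label{split}
h^\infty(x,x')=h^\infty(x,a_j)+h^\infty(a_j,x'),\qquad (x,x')\in G\times G'.
\end{equation}
By Lemma \ref{finite} we may assume that $G\cap\mathcal{N}_0=\{x_0\}$ and $\partial G'\cap\mathcal{N}_0=\varnothing$.

Let $y\in X_0$. By (\ref{source}) and (\ref{split}), the function $v(x)+h^\infty(x,x')+h^\infty(x',y)$ on $G\times G'$ equals
$$
v(a_i)+\big[h^\infty(a_i,x)+h^\infty(x,a_j)\big]+\big[h^\infty(a_j,x')+h^\infty(x',y)\big].
$$
The two brackets have minima $h_{ij}$ and $h^\infty(a_j,y)$. By (\ref{rep}) and (\ref{mane}) these are attained only in $\mathcal{N}_0$. Thus the values on $\partial(G\times G')$ exceed the minimum by some $b>0$, which can be taken independent of $y$ and $u$.

For a class $\bar c$, let $h_{\bar c}(x,y)$ be the minimum of $\int(L-\bar c+\alpha(c))$ over curves from $x$ to $y$ with duration in $[N,N']$. Choose first $N\ge\tau$ and then $N'$ so large that $|h_c-h^\infty|<b/10$ on $X_0\times X_0$. The same bound holds for $h_{c_1}$ and $h_{c_2}$ if $c_1,c_2$ are close to $c$.

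Let $u$ be the lift of a function showing that $c_1$ is reached. We minimize
$$
u(x^-)+h_{c_1}(x^-,x)+(c_1'-c_2')\cdot(x-x_0)+h_{c_2}(x,x')+h_{c_2}(x',y)
$$
over $(x^-,x,x')\in X_0\times G\times G'$. If the linear term is smaller than $b/10$ on $G$, every minimizer has $(x,x')$ in the interior of $G\times G'$. The first variation shows that the momentum is continuous at $x$ and at $x'$. So the three arcs form one orbit. It starts from $\mathcal{G}(u,c_1)$, and its action stays in $\Omega_0$ by Lemma \ref{loc}.

The final states of all these minimizers form a compact subset of $\mathcal{W}$. This subset contains $\mathcal{G}(u^+,c_2)$, where $u^+\in C(\T^n)$ is obtained by minimizing also over the lifts of the end point.
\end{proof}

\subsection{Connecting orbits along a level curve}
Let $\Lambda\subset\Z^d$ be a primitive lattice of rank two. A basis of $\Lambda$ defines a projection $\pi:\T^d\to\T^2$. We say that $c$ {\it has a hole} if $\pi(\mathcal{N})$ misses a closed disc $D$.

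\begin{pro}\label{typec}
Suppose that $c$ has a hole and does not minimize $\alpha$ on the plane $c+\Lambda\otimes\R$. Let $c_1,c_2$ be classes of this plane, close enough to $c$, with $\alpha(c_1)=\alpha(c_2)$. If $c_1$ is reached then so is $c_2$.
\end{pro}
\begin{proof}
There are a primitive $k\in\Lambda$ and $t>0$ with $\alpha(c-tk)<\alpha(c)$. Choose coordinates $(y_1,y_2)$ on $\T^2$ with $y_1=k\cdot\theta$. We work on the infinite cyclic cover of $\T^d$ on which $y_1$ is real valued.

On $\R\times\T$ there is a smooth 1-form that vanishes for $y_1\le-2$, equals $dy_2$ for $y_1\ge2$, and is closed outside one lift of $D$. Using it we construct a form $\eta$ that equals $c_1$ for $y_1\le-2$, equals $c_2$ for $y_1\ge2$, and is closed outside one lift $\hat D$ of $\pi^{-1}(D)$. Moreover $\eta\to c$ in $C^2$ as $c_1,c_2\to c$. Put $A_\eta=\int(L-\eta+\alpha(c_1))$. The constants below depend only on $L$, $c$, $k$ and $D$.

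{\it Step 1: minimizers move to the right.} Minimizers have bounded speed. Apply the lower bound for $A_{c-tk}$ to a curve with this speed bound, duration $T$ and displacement $\Delta y_1$. For $\eta$ close to $c$ we obtain
\begin{equation}\label{drift}
A_\eta+t\,\Delta y_1\ge\kappa T-C,\qquad\kappa>0.
\end{equation}
The same holds for $A_c$, $A_{c_1}$ and $A_{c_2}$. Cutting a curve at its first and last visits to $\{|y_1|\le2\}$, we deduce $A_\eta\ge-C$.

From any point, one can follow a forward calibrated curve for $c_1$ until $y_1\ge2$, then one for $c_2$, and use the last unit of time to reach a lift of any prescribed point. By (\ref{drift}) this curve has action at most $C$, whatever its duration. Consider now a curve that minimizes $A_\eta$ for given initial point, duration and projection of the end point. All its arcs have action at most $C$, and therefore satisfy
\begin{equation}\label{drift2}
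\Delta y_1\ge T/C-C.
\end{equation}

{\it Step 2: the variational problem.} Let $\mathcal{G}(u,c_1)$ be relatively compact in $\mathcal{W}$. For $x\in\T^n$ let $u^+(x)$ be the minimum of
\begin{equation}\label{funct}
u(\gamma(0))+\vartheta\sqrt{1+(y_1(\gamma(0))+M)^2}+A_\eta(\gamma)
\end{equation}
over curves that start at time $0$, have integer duration in $[N,N']$, and end at any lift of $x$.

Choose $\vartheta>0$ so small that the closed $\vartheta|k|$-neighborhood of $\mathcal{G}(u,c_1)$ lies in $\mathcal{W}$. For a minimizer, the second term in (\ref{funct}) is at most $C+2\max|u|$. Choose $M$ so large that minimizers start in $\{-2M\le y_1\le-M/2\}$. By (\ref{drift2}) we can then choose $N\ge\tau$ so that they end in $\{y_1\ge M\}$. Finally, choose $N'$ so that $u^+$ is within $1/M$ of the infimum over all durations at least $N$.

{\it Step 3: minimizers avoid $\hat D$} if $c_1,c_2$ are close to $c$ and $M$ is large, the required closeness being independent of $u$. Otherwise there is a sequence of minimizers $\gamma_l$, with $c_1,c_2\to c$ and $M\to\infty$, that meet $\hat D$. They do so far from both ends. Centered there, a subsequence converges to an orbit $\gamma$ defined on $\R$, with bounded $c$-action.

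The projection of $\gamma$ is not semi-static. Hence one of its arcs can be replaced, in $\T^d$, by an arc whose action is smaller by some $3b>0$. At a late time $a$ at which $\gamma$ is near the Aubry set, insert a loop of action less than $b$. This loop can be arbitrarily long, and then its displacement is large and positive by (\ref{drift}). We may thus assume that the two changes together increase both the duration and the displacement.

Make the same changes on $\gamma_l$. By (\ref{drift2}), the part of $\gamma_l$ after time $a$ lies in $\{y_1\ge2\}$. It is translated to the right, so its action is unchanged. For large $l$ the value of (\ref{funct}) decreases by at least $b$. This contradicts the choice of $N'$.

{\it Step 4.} Minimizers are therefore orbits of $L$, and they start in $\mathcal{W}$. Replace an arc of duration $\tau$ by a minimizer in $\T^d$ with the same duration and projected end points. The rest of the curve is translated by a bounded amount. By (\ref{drift2}), the resulting change in its action tends to zero as $\eta\to c$. Hence Lemma \ref{loc} applies to every arc of duration $\tau$ when $c_1,c_2$ are close to $c$. As before, $\mathcal{G}(u^+,c_2)$ is relatively compact in $\mathcal{W}$.
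\end{proof}

\section{The flat of a mechanical system}

Let $m\in\{1,2\}$. Consider a flat metric $|\cdot|$ on $\T^m$ and the Lagrangian
\begin{equation}\label{model}
\bar L(y,\dot y)=\tfrac12|\dot y|^2-U(y),\qquad U\in C^2(\T^m).
\end{equation}
We normalize $\max U=0$. Classes are denoted by $p\in\R^m$, and the $\alpha$-function by $\bar\alpha$. In this section we assume that {\it all classes have finite complexity}.

For $E\ge0$ let $\|g\|_E$ be the infimum of the Jacobi length $\int\sqrt{2(E-U)}\,|\dot y|$ over closed curves of homology class $g$. By the Maupertuis principle,
$$
\F_E:=\{\bar\alpha\le E\}=\{p:\ p\cdot g\le\|g\|_E\ \text{ for all }g\in\Z^m\}.
$$
Each maximum point of $U$ is a minimal set for $p=0$, so there are finitely many of them. Hence, even for $E=0$, the Jacobi length defines a metric with the usual topology, shortest closed curves exist, and $\|g\|_0\ge|g|/C$. In particular $0$ is an interior point of the flat $\F_0$.

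From now on $m=2$. For a primitive $g$ we work on the cylinder $\R^2/\Z g$. By the chord theorem of Hopf \cite{Ho}, a plane curve whose end points differ by $Ng$ contains two points that differ by $g$. Thus a closed curve of degree $N\ge2$ in the cylinder contains a loop of degree $\pm1$. Removing such loops repeatedly gives Hedlund's identity $\|Ng\|_E=N\|g\|_E$ \cite{He}. It follows that the face
$$
\F_E(g)=\{p\in\F_E:\ p\cdot g=\|g\|_E\}
$$
is non-empty. If it is a segment, its relative interior points are locked by the primitive covector that annihilates $g$. For $E>0$ the next lemma goes back to Mather \cite{Ma1} and Bangert \cite{Ba}.

\begin{lem}\label{face}
Let $g$ be primitive and suppose that $\F_E(g)$ is a single point $p^*$. Then $E=0$, and the set $\mathcal{Z}=\{g'\in\Z^2:p^*\cdot g'=\|g'\|_0\}$ contains vectors on both sides of the line $\R g$.
\end{lem}
\begin{proof}
We may assume $g=(0,1)$. Let $\sigma$ be the translation by $(1,0)$ of the cylinder. Fix a weak KAM solution $u$ for $p^*$. The {\it defect} of a path is its Jacobi length minus $p^*\cdot\Delta y+\Delta u$. It is non-negative, and it vanishes on the shortest closed curves of class $g$.

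Away from the maximum points of $U$, these closed curves consist of semi-static orbits. Apply finite complexity to the family of these orbits and let $s\to0$. By compactness, $J$ of the shortest curves cover all the others in $\T^2$. Thus their union $\mathcal{U}$ in the cylinder is a locally finite union of shortest curves.

Fix one of them, $\gamma$. We claim that $\gamma$ and $\sigma\gamma$ lie in the same component of $\mathcal{U}$. We may assume they are disjoint, so that the curves $\sigma^l\gamma$ are ordered. For $t>0$ the classes $p^*\pm t\,dy_1$ are not in $\F_E$. Hence there are closed curves in $\T^2$, with first homology coordinate $g_1'$ of either sign, whose defect is less than $t|g_1'|$. Lift them, and cut the lifts where they first meet the successive curves $\sigma^l\gamma$. We obtain a path from $\gamma$ to $\sigma\gamma$ and a path back, each of defect at most $t$.

Join these two paths along $\gamma$ and $\sigma\gamma$ to form a closed curve of positive degree and defect at most $2t$. A loop of degree $-1$ has defect at least $2\|g\|_E$. So for small $t$ our curve splits into loops of degree one, each of defect at most $2t$. Letting $t\to0$, we find a continuum in $\mathcal{U}$ joining $\gamma$ to $\sigma\gamma$. This proves the claim.

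Hence there is a finite chain of shortest curves from $\gamma$ to $\sigma\gamma$, each meeting the next. Following them in their positive direction, we get paths of zero defect from a point $x\in\gamma$ to $\sigma x$ and from $\sigma x$ to $x$. They project to closed curves of zero defect whose classes lie on both sides of $\R g$. If $E>0$, curves of zero defect have no corners, so these curves would coincide with $\gamma$. Therefore $E=0$.
\end{proof}

For potentials with a non-degenerate maximum, the edges and vertices of $\F_0$ are analyzed in \cite{Ch}. We need the following statement without that assumption.

\begin{pro}\label{vertex}
If $\F_0(g)=\{p^*\}$, then the Ma\~n\'e set of $p^*$ misses a closed disc. Moreover, there is a primitive $g^*$ such that $\F_0(g^*)$ is a non-trivial segment containing $p^*$.
\end{pro}
\begin{proof}
By Lemma \ref{face} there are closed curves $\gamma,\gamma'$ of zero defect with independent classes. The components of the complement of their lifts to $\R^2$ have bounded diameter. Both curves lie in the Aubry set. So they can meet each other only at maximum points of $U$, and a semi-static orbit that meets one of them is contained in it. A non-constant orbit does not pass through a maximum point. Consequently the lifts of all semi-static orbits have bounded diameter, and hence bounded Jacobi length.

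In a closed disc containing no maximum point, each of these orbits has bounded Euclidean length. By finite complexity, the Ma\~n\'e set has area $O(s)$ in a smaller disc, for every $s$. Being closed, it misses a disc.

Any closed curve of zero defect and non-zero class meets $\gamma$ or $\gamma'$. It is therefore a concatenation of semi-static orbits joining maximum points, and splits into cycles that visit each maximum point at most once. These cycles have bounded homology. Thus the cone spanned by $\mathcal{Z}$ is finitely generated. It contains no line, since $p^*$ is positive on $\mathcal{Z}\setminus\{0\}$. Let $g^*$ be the primitive vector on one of its extreme rays. Then $p^*\in\F_0(g^*)$, and this face is not a point by Lemma \ref{face}.
\end{proof}

\section{Crossing a resonance}

\subsection{Approximations of the mechanical system}
Let $L$ be a time-periodic Tonelli Lagrangian. Let $k^1,\dots,k^m$ be a basis of a primitive lattice $\Lambda\subset\Z^d$, and let $y=\pi\theta=(k^a\cdot\theta)_a\in\T^m$. Rescale time by a constant factor, and complete $\dot y$ to a system of affine coordinates $(\dot y,w)$ on the space of velocities. Let $\hat L$ be a positive multiple of $L-c^0-dS$, where $c^0$ is a class and $S$ is a function on $\T^d$.

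\begin{defi}
We call $\hat L$ an {\rm $(R,e)$-approximation} of (\ref{model}) if the following two conditions hold.

{\rm(A1)} \ $\big|\hat L-\bar L-\frac12|w|^2\big|\le e\,(1+|\dot y|^2+|w|^2)$.

{\rm(A2)} \ Given a path $y:[0,T]\to\T^m$ with $T\ge1$ and points $\theta,\theta^+$ above its ends, there is a curve from $\theta$ to $\theta^+$ with $|w|\le R/T$, whose duration is within $e$ of $T$ and whose projection is a linear reparametrization of $y$.
\end{defi}

Subtracting $p\cdot\dot y$ from $\hat L$ identifies $\R^m$ with $c^0+\Lambda\otimes\R$. We write $\hat\alpha(p)$ for the $\alpha$-function of $\hat L$. In the next two lemmas $\bar L$ and $R$ are fixed, $p$ is bounded, and $o(1)$ refers to $e\to0$, uniformly over all approximations. Let $\bar\Phi_p$ denote the function $\Phi_p$ for $\bar L$.

\begin{lem}\label{compare}
We have $\hat\alpha=\bar\alpha+o(1)$. If $u$ is a backward weak KAM solution of $\hat L$ for the class $p$, then
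\begin{equation}\label{dominate}
u(\theta^+)-u(\theta)\le\bar\Phi_p(\pi\theta,\pi\theta^+)+o(1).
\end{equation}
Along a curve calibrated by $u$, the integral of $|\dot y|^2+|w|^2$ over a unit time interval is bounded. On calibrated arcs of bounded duration, the $\bar L$-action of the projection is at most the increment of $u$ plus $o(1)$.
\end{lem}
\begin{proof}
The first statement follows by projecting closed curves, using (A1), and by lifting long closed curves, using (A2). A calibrated arc of unit duration has bounded action, as one sees by comparing it with the lift of a straight segment. With (A1), this gives the last two statements.

Given $\delta>0$, the value $\bar\Phi_p(\pi\theta,\pi\theta^+)$ is attained up to $\delta$ by a path whose duration and speed are bounded in terms of $\delta$. Take a calibrated arc of duration $T$ ending at $\theta$. Append that path to its projection, and lift the result so that it has the same initial point and ends at $\theta^+$. Comparing actions gives (\ref{dominate}) with error at most $\delta+C/T+o(1)$, for each fixed $\delta$ and $T$.
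\end{proof}

\begin{lem}\label{transfer}
Assume that all classes of $\bar L$ have finite complexity.

{\rm1.} If $p$ is locked by $k\in\Z^m$ for $\bar L$, then for small $e$ all classes in a fixed neighborhood of $p$ are locked by $k$ for $\hat L$.

{\rm2.} If $m=2$ and the Ma\~n\'e set of $p$ for $\bar L$ misses a closed disc, then for small $e$ all classes in a fixed neighborhood of $p$ have a hole for $\hat L$.
\end{lem}
\begin{proof}
A small change of $p$ can be absorbed in the error in (A1). So it suffices to treat $p$ itself. By Lemma \ref{compare}, as $e\to0$ the projections of semi-static curves of $\hat L$ subconverge, locally uniformly, to semi-static curves of $\bar L$. This proves part 2.

For part 1, let $\bar\alpha$ be constant on $p+[-2\beta,2\beta]k$, and let $q\in p+[-\beta,\beta]k$. A closed curve of class $g$ has $q$-action at least $\beta|k\cdot g|$ for $\bar L$. All these $q$ have the same minimal measures. Choose one point in each of the finitely many minimal sets in their supports, and let $J$ be the number of these points.

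Given $s>0$ and a bound on the action, there is $T$ such that every curve of duration $T$ obeying this bound passes within $s$ of a chosen point. Otherwise a limit of such curves would give a minimal measure whose support avoids them all.

Take an orbit in the support of a $q$-minimal measure of $\hat L$, and a backward solution $u$. By Lemma \ref{compare}, for small $e$ we can cut the orbit into arcs of duration in $[1,T+1]$ whose ends project within $s$ of the chosen points. Complete the projected arcs by short segments to paths between these points. By (\ref{dominate}), the values of $u$ above one of the $s$-balls differ by at most $Cs+o(1)$.

Hence any closed curve made of at most $J$ of these paths has action at most $J(Cs+o(1))$. This is less than $\beta$ if $s$ and then $e$ are small, so its class is annihilated by $k$. Removing such cycles from a long piece of the orbit leaves at most $J$ paths. Thus $k\cdot y$ is bounded on the lifted orbit. All subgradients of $\hat\alpha$ at $q$ are therefore annihilated by $k$, and $\hat\alpha$ is constant on $p+[-\beta,\beta]k$.
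\end{proof}

\subsection{Good potentials}
Two classes of an $(R,e)$-approximation are {\it linked} if they are joined, in the ball $\{|p|\le1/e\}$, by finitely many paths of the following kinds:

(a) a path of locked classes;

(b) for $m=2$, a path of classes with a hole on which $\hat\alpha$ is constant and larger than $\min\hat\alpha$.

\begin{defi}
A potential $U$ is {\rm $(R,e)$-good} if the following holds for every flat metric with eigenvalues in $[1/R,R]$ and every $(R,e)$-approximation of (\ref{model}). The class $0$ is locked by $dy_1$, and every class $p$ with $|p|\le R$ that is locked by $dy_1$ is linked to $0$.
\end{defi}

Adding a constant to $U$ does not affect this property. It is immediate from (A1) that
\begin{equation}\label{robust}
U\text{ is }(R,e)\text{-good},\quad\|U'-U\|_{C^0}\le e/2\quad\Longrightarrow\quad U'\text{ is }(R,e/2)\text{-good}.
\end{equation}

\begin{theo}\label{good}
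Suppose that all classes of (\ref{model}) have finite complexity, for all flat metrics. Then for every $R$ there is $e>0$ such that $U$ is $(R,e)$-good.
\end{theo}
\begin{proof}
Small changes of the metric can be absorbed in (A1), so by compactness we may fix the metric. Interior points of $\F_0$ are locked by every primitive covector. By Lemma \ref{transfer}, for each $\delta>0$ and small $e$ the function $\hat\alpha$ is constant, hence minimal, on $(1-\delta)\F_0$. This settles the case $m=1$.

Let $m=2$. Call $p_2$ the height of $p$, and let $b=\|(0,1)\|_0$ be the largest height in $\F_0$. By symmetry we consider only heights $p_2\ge0$. On a horizontal line, the classes locked by $dy_1$ form an interval, namely the interior of the set where the $\alpha$-function takes its minimum on the line.

By Lemma \ref{face}, each horizontal line of height different from $b$ contains a class locked by $dy_1$ for $\bar L$. This is also true at height $b$ if the top face of $\F_0$ is a segment. Lemma \ref{transfer} gives a ball about each such class that is locked for $\hat L$. A compact interval of such heights is covered by the heights of finitely many balls. So for small $e$ the classes locked by $dy_1$ with heights in this interval are all linked. If the top face is a segment, the proof is complete.

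Suppose that the top face is a point $p^*$. By Proposition \ref{vertex} and Lemma \ref{transfer}, there is a ball $O$ about $p^*$ in which all classes have a hole. There is also a ball $O'\subset O$ of locked classes, centered at a relative interior point of the segment $\F_0(g^*)$.

Choose $\delta>0$ so that $O'$ meets the interior of $(1-\delta)\F_0$, and so that every convex body between $(1-\delta)\F_0$ and $(1+\delta)\F_0$ has the following property: each of its highest points is joined to $O'$ by an arc of its boundary contained in $O$. This is possible because, as $\delta\to0$, the highest points tend to $p^*$ and the radial projection of the boundary onto $\partial\F_0$ tends to the identity.

Next choose $b'>b$ close to $b$. If $e$ is small and $p$ minimizes $\hat\alpha$ on a line of height in $[0,b']$, then
$$
(1-\delta)\F_0\subset\{\hat\alpha\le\hat\alpha(p)\}\subset(1+\delta)\F_0.
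$$

Let $p$ be locked by $dy_1$. If its height exceeds $b'$, it is linked to such a class of height $b'$, as above. So we may assume $p_2\in[0,b']$. If $\hat\alpha(p)=\min\hat\alpha$, the segment from $p$ to $0$ is locked, by convexity. Otherwise $p$ is a highest point of its sublevel set. A path of kind (b) joins it to $O'$, and a path of kind (a) joins $O'$ to $0$.
\end{proof}

\begin{cor}\label{uniform}
Given $R$, an integer $l\ge3$ and $\delta>0$, there is $e>0$ with the following property. Let $(U_a)_{a\in[0,1]^d}$ satisfy $\|U_a\|_{C^3}\le R$ and $\|U_a-U_{a'}\|_{C^0}\le R|a-a'|$. Then there is $W$ with $\|W\|_{C^l}\le\delta$ such that all the potentials $U_a+W$ are $(R,e)$-good.
\end{cor}
\begin{proof}
The closure of the set of such families in the uniform norm is compact, and consists of Lipschitz families of $C^2$ potentials. By (\ref{robust}) it is enough to treat one family. Proposition \ref{generic}, with $a$, the metric and the class as parameters, provides $W$ such that Theorem \ref{good} applies to every $U_a+W$. By (\ref{robust}) and compactness, $e$ can be chosen independent of $a$.
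\end{proof}

\section{Proof of the main theorem}

Fix $H^0\in\mathfrak{D}^r_\omega$. All estimates below are uniform for $H$ in a small neighborhood of $H^0$.

\subsection{Reduction to a time-periodic system}
Write $H=T+G$, where $T$ is the Taylor polynomial of degree $[r]$. We call $G$ the {\it flat part} of $H$. Birkhoff's construction gives an analytic symplectic map $\Psi=\mathrm{id}+O(|z|^2)$, depending only on $T$ and continuously so, and a polynomial $\tilde h$, such that
\begin{equation}\label{bnf}
H\circ\Psi=\tilde h(\tilde I)+F,\qquad F=G\circ\Psi+(T\circ\Psi-\tilde h).
\end{equation}
The last term is analytic and is $O(|z|^{[r]+1})$.

Since $\omega$ has components of both signs, we can number the coordinates so that $\omega_0$ has the sign of the torsion. Dividing $H$ by $\omega_0$, we assume that $\omega_0=1$ and that the torsion is positive. This may reverse time, which is harmless because we shall construct orbits in both directions.

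The cone $\mathcal{C}=\{I\in\R^n:\ I_i>0,\ \omega'\cdot I<0\}$ is open, convex and non-empty. Solving $\tilde h=0$ gives $I_0=-h(I)$, where
$$
h(I)=h_2(I)+O(|I|^3),\qquad h_2(I)=\omega'\cdot I+\tfrac12\langle QI,I\rangle,\qquad Q>0.
$$
Let $\rho$ be small and let $I/\rho$ range over a compact subset of $\mathcal{C}$. There the zero level of $H\circ\Psi$ is a graph $I_0=-\mathsf{H}(\theta,I)$. With $\theta_0$ as time, the flow on it is the Hamiltonian flow of $\mathsf{H}$. As a function of $(\theta,I/\rho)$, the difference $\mathsf{H}-h$ has $C^r$ norm $O(\rho^{r/2})$.

At the scale $j$ we use the notation
$$
\rho=2^{-j},\qquad K=\rho^{-1/d},\qquad\epsilon=(\sqrt\rho/K)^r,
$$
and $o(1)$ refers to $j\to\infty$.

\subsection{The resonant path}
For a covector $k$ put
$$
\|k\|_\rho=\frac{|k'|}{K}+\frac{|k\cdot\omega|}{K\rho}.
$$
The map $k\mapsto(k'/K,\,k\cdot\omega/(K\rho))$ has determinant $\pm1$. Since $K\rho=K^{1-d}$ and $\omega$ is badly approximable, $\|k\|_\rho\ge1/C$ on $\Z^d\setminus\{0\}$. So the images of $\Z^d$ stay in a compact set of lattices. This remains true if $\omega$ is replaced by a vector $\varpi=(1,\varpi')=\omega+O(\rho)$.

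\begin{lem}\label{plane}
For almost every pair $v_+,v_-\in\{0\}\times\R^n$, the plane $\Pi=\omega+\R v_++\R v_-$ has the following property. For large $j$, for all $\varpi\in\Pi$, and for all independent $k_1,k_2,k_3\in\Z^d$ of norm at most $1/\rho$,
$$
\max_a|k_a\cdot\varpi|\ge\rho^{8d+3}.
$$
\end{lem}
\begin{proof}
The number $(k_1\wedge k_2\wedge k_3)(\omega,v_+,v_-)$ is a quadratic polynomial in $(v_+,v_-)$. Its norm is at least $|k_1\cdot\omega|/(C|k_1|)\ge\rho^d/C$. In a bounded set, it is smaller than $\rho^{8d}$ in absolute value on a set of measure $O(\rho^{7d/2})$. There are $O(\rho^{-3d})$ triples, so the Borel--Cantelli lemma applies. The polynomial does not change when $\omega$ is replaced by $\varpi$, and it is then bounded by $C\rho^{-2}\max_a|k_a\cdot\varpi|$.
\end{proof}

Choose independent $v_\pm$ as in the lemma, with $v_\pm'\in Q\mathcal{C}$ for the matrix $Q$ of $H^0$. Consider the points $\omega+2^{-j}v_\pm$, where the sign is that of $(-1)^j$. The line through the points with indices $j$ and $j+1$ is cut out on $\Pi$ by a real covector of bounded $\|\cdot\|_\rho$-norm, whose slope on $\Pi$ is of order $K$.

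Multiply this covector by a large constant, round it to a nearest point of $\Z^d$ in that norm, and divide by the greatest common divisor. We obtain a primitive $k_j$, with $\|k_j\|_\rho\le C$, whose zero line in $\Pi$ is as close to the given line as we wish, relative to the scale $\rho$. Consecutive lines meet at angles bounded away from zero. Let $\varpi_j$ be the intersection of the lines of $k_{j-1}$ and $k_j$, and let $\Gamma_j=[\varpi_j,\varpi_{j+1}]$.

For $\varpi\in\Gamma_j$ let $c(\varpi)$ be the class with zero time component such that $\nabla h(c(\varpi)')=\varpi'$. There is a compact set $\Omega\subset\mathcal{C}$ whose interior contains a fixed compact set containing all the points $c(\varpi)'/\rho$, for large $j$ and for $H$ near $H^0$. Choose a cut-off function $\chi$, compactly supported in $\mathcal{C}$ and equal to $1$ on $\Omega$. Let $\tilde\Omega$ be a compact subset of the open positive orthant of $\R^d$ that is a neighborhood of $\{(-\omega'\cdot I,I):I\in\mathrm{supp}\,\chi\}$. We extend $\mathsf{H}$ from $\rho\Omega$ by
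\begin{equation}\label{extension}
\mathsf{H}_j=\chi(I/\rho)\,\mathsf{H}(\theta,I)+\big(1-\chi(I/\rho)\big)\big(h_2(I)+V_j(\theta)\big).
\end{equation}
Here $V_j$ is any function with $\|V_j\|_{C^r}\le\rho^r$; it will be specified later. For large $j$ this Hamiltonian satisfies the assumptions of Section 2 with $\mu=C\rho^{r/2}$.

Let $A$ be a large constant. Let $\Gamma_j^2$ be the set of $\varpi\in\Gamma_j$ for which some $k\in\Z^d\setminus\Z k_j$ satisfies
\begin{equation}\label{double}
|k|\le AK,\qquad|k\cdot\varpi|\le A^{d+1}K\sqrt\epsilon.
\end{equation}
Let $\Gamma_j^1$ be the closure of $\Gamma_j\setminus\Gamma_j^2$. Both end points of $\Gamma_j$ belong to $\Gamma_j^2$.

On $\Gamma_j^1$ we put $m=1$ and $\Lambda=\Z k_j$, with basis $k^1=k_j$. On $\Gamma_j^2$ we put $m=2$ and let $\Lambda$ be the primitive lattice of rank two containing $k_j$ and $k$. By Lemma \ref{plane} it is unique, and locally constant on $\Gamma_j^2$. It has a basis $k^1=k_j$, $k^2=ak_j+a'k$ with $|a|,|a'|\le1$. At each scale, the number of projections $\pi:\T^d\to\T^m$ obtained in this way is bounded in terms of $A$.

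For a function $f$ on $\T^d$ let $[f]_\Lambda$ be the sum of its Fourier modes in $\Lambda\setminus\{0\}$. It is a function of $y=\pi\theta$. The {\it resonant potentials} of the flat part $G$ are
$$
U_{\pi,\tilde I}[G]=\epsilon^{-1}\big[G(\cdot,\tilde I)\big]_\Lambda,\qquad\tilde I\in\rho\tilde\Omega .
$$
They are computed in the original coordinates, and are linear in $G$. The following statement is proved in Appendix A.

\begin{pro}\label{normal}
There are constants $C$ and $R_1$, independent of $A$, and a constant $R_2=R_2(A)$, such that the following holds for large $j$ and $m=1,2$.

{\rm1.} We have
$$
\|U_{\pi,\tilde I}[G]\|_{C^3}+\frac\rho K\|\partial_{\tilde I}U_{\pi,\tilde I}[G]\|_{C^0}\le R_m .
$$
The linear maps $G\mapsto U_{\pi,\tilde I}[G]$ from $C^r$ to $C^0$ are bounded uniformly in $j$, $\pi$ and $\tilde I$.

{\rm2.} For $\varpi\in\Gamma_j^m$, the Lagrangian of $\mathsf{H}_j$ yields an $(R_m,e)$-approximation of a system (\ref{model}), with a metric whose eigenvalues are in $[1/R_m,R_m]$ and with $U=U_{\pi,\tilde I}[G]$ for some $\tilde I\in\rho\tilde\Omega$. Here $e=C/A+o(1)$ if $m=1$, and $e=o(1)$ if $m=2$.

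{\rm3.} Up to its time component, the class corresponding to $p\in\R^m$ is
$$
c(\varpi)+\frac{\sqrt\epsilon}K\sum_a\big(p_a-p_a(\varpi)\big)k^a.
$$
Here $p(\varpi)$ is continuous in $\varpi$ for each $\pi$, satisfies $|p(\varpi)|\le R_m$, and vanishes if $\Lambda$ annihilates $\varpi$.
\end{pro}

\subsection{A ball of Hamiltonians with good resonances}

\begin{pro}\label{ball}
Every neighborhood of $H^0$ contains a ball $\mathfrak{B}$ for which there are $A$ and $j_0$ with the following property. For $H\in\mathfrak{B}$, $j\ge j_0$ and $\varpi\in\Gamma_j^m$, the approximation in Proposition \ref{normal} is an $(R_m,e_m)$-approximation of a system with an $(R_m,e_m)$-good potential. The numbers $e_1,e_2>0$ depend only on $\mathfrak{B}$.
\end{pro}
\begin{proof}
We begin with $m=1$. For every large $j$, cover $\rho\tilde\Omega$ by cubes of a grid of side $\rho/K$. Consider all triples consisting of a scale $j$, one of its projections $\pi$ of rank $m$, and one of its cubes. Call two triples adjacent if their doubled cubes meet. Each triple has a bounded number of neighbors. So we can color the triples with finitely many colors, adjacent triples having different colors.

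Take the first color and a small $\delta_1>0$. For each triple of this color, apply Corollary \ref{uniform} with $l=[r]+1$ to the family $U_{\pi,\tilde I}[G]$, where $\tilde I$ ranges over the cube. This is allowed by part 1 of Proposition \ref{normal}, which also holds for a slightly larger set $\tilde\Omega$. We get a function $W$ on $\T^m$ with $\|W\|_{C^l}\le\delta_1$. Add to $G$ the term
$$
\epsilon\,\psi(\tilde I)\,W(\pi\theta),
$$
where $\psi$ equals $1$ on the cube and is supported in the doubled cube.

In Cartesian coordinates, the derivatives of order $a\le l$ of this term are bounded by $C\delta_1(\sqrt\rho/K)^{r-a}$. By interpolation its $C^r$ norm is at most $C\delta_1$. The supports of the terms of one color are disjoint. So their sum, over all scales, is a function with zero Taylor polynomial and with $C^r$ norm at most $2C\delta_1$. After this change all the potentials of the first color are $(R_m,e)$-good, with the same $e$.

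Treat the other colors in turn. At each stage choose the size of the perturbation so small that, by (\ref{robust}), the potentials already treated remain good with half of their margin. Since there are finitely many colors, we end with a common margin $4e_1>0$ for all potentials of rank one.

Now fix $A$ so large that $C/A<e_1/2$. This determines $R_2$ and the projections of rank two. Repeat the construction for them, with perturbations small enough to keep the margin $2e_1$ in rank one. We obtain a margin $2e_2>0$ in rank two. The total perturbation is arbitrarily small in $C^r$. By (\ref{robust}) the margins $e_1,e_2$ persist in a ball $\mathfrak{B}$ about the perturbed Hamiltonian. Finally choose $j_0$ so that the errors in Proposition \ref{normal} are below $e_1$ and $e_2$.
\end{proof}

\subsection{End of the proof}
Choose $\varrho>0$ such that, for all $H\in\mathfrak{B}$, the points of the zero level with $I\in2^{-j_0}\Omega$ satisfy $|z|>\varrho$. For $\varrho'>0$ let $\mathfrak{O}(\varrho')$ be the set of $H\in\mathfrak{B}$ that have an orbit segment in the interior of $B$ from $\{|z|<\varrho'\}$ to $\{|z|>\varrho\}$, and another in the opposite direction. This set is open. We show that it is dense.

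Let $H\in\mathfrak{B}$, and choose $j_1$ so large that the part of the zero level at the scale $j_1$ lies in $\{|z|<\varrho'\}$. Let $\tilde\chi$ be a cut-off function, compactly supported in the open orthant and equal to $1$ on $\tilde\Omega$. Add to $H\circ\Psi$ the finite sum
$$
\sum_{j=j_0}^{j_1}\tilde\chi(2^j\tilde I)\,V_j(\theta),
$$
where the $V_j$ are independent random functions as in Appendix B, with $l=[r]+1$. We take them so small that the perturbed Hamiltonian is in $\mathfrak{B}$ and as close to $H$ as we wish. Its Taylor polynomial is unchanged. We use the same $V_j$ in (\ref{extension}).

When the other functions are fixed, $\mathsf{H}_j$ depends on $V_j$ only through its value at $\theta$, and the derivative with respect to this value is $1+O(\rho)$. By Proposition \ref{generic} and Fubini's theorem, almost surely all classes of all the $\mathsf{H}_j$ have finite complexity. Fix such a perturbation.

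Let $\mathcal{W}$ be the set of points of the zero level with $\theta_0=0$, in the domain of the coordinates $(x,I)$, whose backward orbit meets $\{|z|<\varrho'\}$. At the scale $j$ we apply Section 2 with $\Omega_0$ equal to the interior of $\rho\Omega$. We may assume $j_0$ so large that all classes with $|p|\le1/e_m$ satisfy the requirement of that section, since $\sqrt\epsilon$ and $\sqrt\mu$ are $o(\rho)$. Whether a class is reached does not depend on the extension $\mathsf{H}_j$. By Propositions \ref{typeh} and \ref{typec}, if one of two linked classes is reached then so is the other.

For $\varpi\in\Gamma_j^m$ let $c^m(\varpi)$ be the class corresponding to $p=0$. It is locked, and its spatial part is continuous in $\varpi$. By Proposition \ref{typeh}, the property that $c^m(\varpi)$ is reached is locally constant on $\Gamma_j^m$.

If $\varpi\in\Gamma_j^1\cap\Gamma_j^2$, then $c^1(\varpi)=c(\varpi)$ is locked by $k_j$. In the approximation of rank two this is the class $p(\varpi)$, which is therefore linked to $0$. So $c^1(\varpi)$ is reached if and only if $c^2(\varpi)$ is. The two closed sets $\Gamma_j^1,\Gamma_j^2$ cover the segment $\Gamma_j$, and $c^2=c$ at its end points. Hence
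$$
c(\varpi_j)\text{ is reached}\quad\Longleftrightarrow\quad c(\varpi_{j+1})\text{ is reached}.
$$

The class $c(\varpi_{j_1})$ is reached, with $u=0$. Thus $c(\varpi_{j_0})$ is reached, by orbits ending with $I\in2^{-j_0}\Omega$. This gives the outward orbit. For the inward orbit, define $\mathcal{W}$ by means of $\{|z|>\varrho\}$ and start from $c(\varpi_{j_0})$. We have shown that $\mathfrak{O}(\varrho')$ is dense.

The set $\bigcap_{q\ge1}\mathfrak{O}(1/q)$ is a dense $G_\delta$ subset of $\mathfrak{B}$. This is the second statement of Theorem \ref{main}.

For the first statement, let $\mathfrak{U}_q$ be the set of Hamiltonians with orbits from every neighborhood of the origin to $\{|z|>1/q\}$. It is a $G_\delta$ set. Let $\mathfrak{V}_q$ be the interior of its closure. Then $\mathfrak{V}_q\setminus\mathfrak{U}_q$ is meager, and we have proved that the open set $\bigcup_q\mathfrak{V}_q$ is dense in $\mathfrak{D}^r_\omega$. Hence $\bigcup_q\mathfrak{U}_q$ is residual in $\mathfrak{D}^r_\omega$. \qed

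\appendix
\section{Normal form}

We prove Proposition \ref{normal}. Let $\varpi\in\Gamma_j^m$ and write $c=c(\varpi)'$. Constants denoted by $C_m$ may depend on $A$ if $m=2$, but not if $m=1$. Since $d\ge3$ and $r>110d$,
\begin{equation}\label{small}
\rho^{r/2-8d-3}=o(\sqrt\epsilon),\qquad K\sqrt\epsilon=o(\rho^{8d+3}),\qquad K\sqrt\rho=o(1).
\end{equation}

\subsection{The resonant potential}
The image of $\Lambda$ under $k\mapsto(k'/K,\,k\cdot\varpi/(K\rho))$ has covolume at least $1/C$. The images of the basis vectors have norm at most $C_m$, and their last coordinates are $o(1)$. Hence the Gram matrix of the vectors $(k^a)'/K$ and its inverse are bounded by $C_m$. In particular $|\sum_an_ak^a|\ge K|(n_a)|/C_m$. Summing Fourier coefficients, we get
\begin{equation}\label{average}
\big\|[f]_\Lambda\big\|_{C^3(\T^m)}\le C_mK^{-s}\|f\|_{C^s(\T^d)},\qquad s=r-1,\ r.
\end{equation}
As a function of $(\theta,\tilde I/\rho)$, the flat part $G$ has $C^r$ norm at most $C\rho^{r/2}\|G\|_{C^r}$. Applying (\ref{average}) to $G$ and to $\partial_{\tilde I}G$ proves part 1.

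Write $\mathsf{H}_j=h_j(I)+P(\theta,I)$, where $h_j=h_2+\chi(I/\rho)(h-h_2)$. The Hessian of $h_j$ is $Q+O(\rho)$ everywhere, and $|\partial_IP|\le C\rho^{r/2-1}$. Put $f=P(\cdot,c)$ and $\tilde I=(-h(c),c)$. We claim that
\begin{equation}\label{potential}
[f]_\Lambda=\epsilon\,U_{\pi,\tilde I}[G]+o(\epsilon)
\end{equation}
in the uniform norm.

By the implicit function theorem, $f=F(\cdot,\tilde I)/\partial_{I_0}\tilde h(\tilde I)+O(\rho^{r-1})$. The denominator is $1+O(\rho)$ and the error is $o(\epsilon)$. The last term in (\ref{bnf}) has $C^r$ norm $o(\rho^{r/2})$ as a function of $\theta$, so it contributes $o(\epsilon)$ by (\ref{average}).

In the variable $z/\sqrt\rho$, the map $\Psi$ is $O(\sqrt\rho)$-close to the identity together with its derivatives. Thus $G\circ\Psi-G$ has $C^{r-1}$ norm $O(\rho^{r/2}\sqrt\rho)$ as a function of $\theta$. By (\ref{average}) it contributes $O(\epsilon K\sqrt\rho)=o(\epsilon)$. This proves (\ref{potential}).

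\subsection{Removal of the non-resonant modes}
Let $N=AK$ if $m=1$, and $N=1/\rho$ if $m=2$. Let $\varphi$ be a smooth even function, supported in the unit ball and equal to $1$ near the origin. Multiplying the Fourier coefficients $f_k$ by $\varphi(k/N)$ changes $f$ by $O(\rho^{r/2}N^{-r})$ in the uniform norm. Define
$$
S(\theta)=-\sum_{k\notin\Lambda}\varphi(k/N)\frac{f_k}{2\pi i\,k\cdot\varpi}\,e^{2\pi ik\cdot\theta}.
$$
Then $f+\varpi\cdot\partial_\theta S=f_0+[f]_\Lambda+O(\rho^{r/2}N^{-r})$. Recall that $|f_k|\le C\rho^{r/2}|k|^{-r}$.

If $m=2$, Lemma \ref{plane} and (\ref{small}) show that all divisors are at least $\rho^{8d+3}$. Hence $|\partial_\theta S|=o(\sqrt\epsilon)$.

If $m=1$, the terms with $|k\cdot\varpi|\ge\rho$ contribute $O(\rho^{r/2-1})=o(\sqrt\epsilon)$ to $\partial_\theta S$. The other terms have $\|k\|_\rho\le CA$, so there are at most $CA^d$ of them. They satisfy $|k|\ge K/C$, because $\|k\|_\rho\ge1/C$, and so $|k||f_k|\le CK\epsilon$. Their divisors are at least $A^{d+1}K\sqrt\epsilon$. Hence $|\partial_\theta S|\le(C/A+o(1))\sqrt\epsilon$.

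Expand $h_j$ at $c$, and use $|\partial_IP|=o(\sqrt\epsilon)$. With $U=U_{\pi,\tilde I}[G]$ and $e$ as in part 2, we obtain for all $\xi\in\R^n$
$$
\Big|\mathsf{H}_j(\theta,c+\partial_xS+\xi)+\partial_{\theta_0}S-\mathrm{const}-\varpi'\cdot\xi-\tfrac12\langle Q\xi,\xi\rangle-\epsilon U\Big|\le e\,(\epsilon+|\xi|^2).
$$
Let $\|\cdot\|$ be the norm defined by $Q^{-1}$. Taking Legendre transforms gives
\begin{equation}\label{lagrangian}
\Big|L-c\cdot\dot x-\dot S+\mathrm{const}-\tfrac12\|\dot x-\varpi'\|^2+\epsilon U\Big|\le Ce\,\big(\epsilon+\|\dot x-\varpi'\|^2\big).
\end{equation}

\subsection{Rescaling}
Let $\varpi_*$ be the vector of $\Lambda^\perp$ with time component $1$ that is closest to $\varpi$ in this norm. Write
$$
dx/d\theta_0-\varpi_*'=\sqrt\epsilon\,(\zeta+w),
$$
where $w$ is annihilated by the $(k^a)'$ and $\zeta$ is orthogonal to all such vectors. Take $K\sqrt\epsilon\,\theta_0$ as the new time. Then $\dot y_a=(k^a)'\cdot\zeta/K$. We define $|\dot y|=\|\zeta\|$ and $|w|=\|w\|$. By the bound on the Gram matrix, the eigenvalues of this metric are in $[1/C_m,C_m]$.

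In these variables
$$
\|dx/d\theta_0-\varpi'\|^2=\epsilon\big(|\dot y-\nu|^2+|w|^2\big),\qquad\nu_a=\frac{k^a\cdot\varpi}{K\sqrt\epsilon}.
$$
Here $\nu=0$ if $m=1$, and $|\nu|\le C_2$ if $m=2$, by (\ref{double}). Let $p(\varpi)$ be the covector dual to $\nu$. Dividing (\ref{lagrangian}) by $\epsilon$ and adding $p(\varpi)\cdot\dot y$ and a constant to the Lagrangian, we get (A1) and part 3.

It remains to check (A2). Give vectors $\Delta\in\R^d$ the norm $K|\Delta'-\Delta_0\varpi_*'|+K\rho|\Delta_0|$, which is equivalent to the dual of $\|\cdot\|_\rho$. In this norm $\Z^d$ again stays in a compact set of lattices. The covolume of $\Lambda^\perp\cap\Z^d$ is comparable to that of $\Lambda$. By Minkowski's second theorem its covering radius is at most $C_m$.

The fibers of $\pi$ are connected because $\Lambda$ is primitive. Hence two points of one fiber differ by a vector $\Delta\in\Lambda^\perp$ with
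$$
|\Delta_0|\le C_m/(K\rho),\qquad|\Delta'-\Delta_0\varpi_*'|\le C_m/K.
$$
Lift the given path with $w=0$. To correct the end point by $\Delta$, change the duration by $K\sqrt\epsilon\,\Delta_0=o(1)$ and add a constant $w$ of size at most $C_m/T$. This proves (A2). \qed

\section{Finite complexity for random potentials}

Generic finiteness statements that hold for all cohomology classes at once were obtained by Bernard and Contreras \cite{BC} for minimal measures. Cheng and Yan \cite{CY} proved a statement of this kind for minimal homoclinic orbits along an invariant cylinder. We use a different argument, an iterated form of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}.

Fix an integer $l\ge3$ and a smooth function $\phi\ge0$ on $\R^m$, equal to $1$ on $[-1,1]^m$ and supported in $[-2,2]^m$. For dyadic $s\le1/8$, a {\it cell} $q$ of size $s$ is the support in $\T^m$ of a function $\phi_q=\phi((\cdot-\theta_q)/s)$ with $\theta_q\in s\Z^m$. For small $\delta>0$ put
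$$
V=\delta\sum_s s^{l+1}\sum_{q\text{ of size }s}\xi_q\phi_q,
$$
where the $\xi_q$ are independent and uniformly distributed in $[-1,1]$. Then $\|V\|_{C^l}\le C\delta$.

\begin{pro}\label{generic}
Let $L_\sigma(\theta,\dot\theta,V(\theta))$ be a family of autonomous or time-periodic Lagrangians on $\T^m$, indexed by a parameter $\sigma$ in a compact subset of a Euclidean space. Assume that they are Tonelli, uniformly in $\sigma$ and $V$, that they are Lipschitz in $\sigma$ for bounded velocities, and that $\partial L_\sigma/\partial V\le-1/2$. Then almost surely, for every $\sigma$, every class has finite complexity.
\end{pro}

Taking countable unions, one may also let $\sigma$ range over a $\sigma$-compact set.

\subsection{An isolation lemma}
Fix a size $s$ and condition on the coefficients of all other sizes. Let $\mathcal{X}$ be a set of curves of bounded duration and speed, not depending on $\xi$. Let $A_\xi$ be the action of $L_\sigma$ plus a constant Lagrangian, for one value of $\sigma$. Write $o_q(\gamma)=\int\phi_q(\gamma)\,dt$. A curve is {\it $b$-minimal} if its action is at most $\inf_{\mathcal{X}}A_\xi+b$.

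\begin{lem}\label{isolation}
Let $t>0$. The probability that there are $b$-minimal curves $\gamma_0,\dots,\gamma_J\in\mathcal{X}$ and cells $q_1,\dots,q_J$ of size $s$ such that
$$
o_{q_i}(\gamma_i)\ge t,\qquad o_{q_i}(\gamma_{i'})=0\quad\text{for }i'<i,
$$
is at most $\big(Cb/(\delta\,t\,s^{l+m+1})\big)^J$.
\end{lem}
\begin{proof}
Fix the cells, which are necessarily distinct. Let $M_0$ be the infimum of the action over curves with $o_{q_i}=0$ for all $i$. For $i\ge1$ let $M_i$ be the infimum over curves with $o_{q_i}\ge t$ and $o_{q_{i'}}=0$ for all $i'>i$. The event in question implies $|M_i-M_0|\le b$ for all $i$.

The number $M_i$ does not depend on $\xi_{q_{i'}}$ for $i'>i$, and it decreases in $\xi_{q_i}$ at a rate at least $\delta s^{l+1}t/2$. The number $M_0$ depends on none of these variables. Integrating in $\xi_{q_J},\dots,\xi_{q_1}$, in this order, bounds the probability by $(2b/(\delta s^{l+1}t))^J$. There are at most $s^{-mJ}$ choices of cells.
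\end{proof}

\subsection{Proof of Proposition \ref{generic}}
We include a bounded set of classes in the parameter $\sigma$. Constants may depend on $\delta$, but not on $\sigma$ or $\xi$. On $X=\R^m/2\Z^m$, semi-static curves have speed at most some $C_0$, their arcs have bounded action, and the action of every curve is bounded below. The end points of a curve of bounded speed and duration at least $1$ can be moved by $O(s)$ at a cost $O(s)$.

{\it Step 1: a bounded number of cells meets all long semi-static arcs.} Let $T=s^{-l-2m-2}$. Let $\mathcal{X}$ be the set of curves of duration $T$ and speed at most $C_0$, with free end points. Take a $1/T$-net of parameters. A semi-static arc of duration $T$ is $C$-minimal for the nearest parameter in the net. Every curve in $\mathcal{X}$ has $o_q\ge s^mT$ for some cell $q$ of size $s$.

Apply Lemma \ref{isolation} with $t=s^mT$. For each point of the net, the probability is at most $(Cs)^J$. The size of the net is bounded by a fixed power of $1/s$. So for a large constant $J$, the probability that such a configuration exists for some point of the net tends to zero with $s$.

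Suppose that none exists, and fix $\sigma$. Choose a semi-static arc of duration $T$, and a cell for which $o_q\ge t$. Choose another arc that avoids this cell, together with a cell of its own, and continue, always avoiding the cells already chosen. Read backwards, a sequence of $J+1$ such arcs is an excluded configuration. Hence at most $J$ cells meet all semi-static arcs of duration $T$.

{\it Step 2: arcs between two cells.} Let $s=s_1^{l+m+3}$ with $s_1$ dyadic. Fix two lifts to $X$ of cells of size $s$. Let $\mathcal{X}$ be the set of curves from the first to the second, with speed at most $C_0$ and duration in $[1,2T+2]$. Take $s/T$-nets for the parameter and for the value of $\alpha$. Semi-static arcs in $\mathcal{X}$ are $Cs$-minimal for the nearest point of these nets.

Apply Lemma \ref{isolation} to the cells of size $s_1$, with $t=s_1/C$. The probability is at most $(Cs_1)^{J'}$. The number of pairs of cells and of points in the nets is bounded by a fixed power of $1/s_1$. So for a large constant $J'$, with probability tending to one there is no such configuration of $J'+1$ curves.

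Almost surely the conclusions of both steps hold for arbitrarily small $s$. Fix such an $s$, a parameter $\sigma$, and a family $\mathfrak{F}$ of semi-static curves. By Step 1, each point of a curve of $\mathfrak{F}$ lies on an arc of that curve, of duration at most $2T+2$, joining two of at most $2^mJ$ lifted cells. We can take the point at least one unit of time from both ends. We regard it as a marked point of the arc.

For each pair of lifted cells, choose such arcs one after another, so that each new marked point is at distance more than $Cs_1$ in $\T^m$ from all the earlier arcs. A cell of size $s_1$ about the new marked point has $o_q\ge s_1/C$ for the new arc, and $o_q=0$ for the earlier ones. By Step 2 the process stops after at most $J'$ arcs.

Therefore all curves of $\mathfrak{F}$ project into the $Cs_1$-neighborhood of at most $(2^mJ)^2J'$ of them. This number does not depend on $s_1$. \qed

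\begin{thebibliography}{FPSS}
\bibitem[Ar]{Ar} V. I. Arnold, {\it Mathematical problems in classical physics}, in: Trends and Perspectives in Applied Mathematics, Springer, 1994, 1--20.
\bibitem[Ba]{Ba} V. Bangert, {\it Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations {\bf 2} (1994), 49--63.
\bibitem[Be]{Be} P. Bernard, {\it The dynamics of pseudographs in convex Hamiltonian systems}, J. Amer. Math. Soc. {\bf 21} (2008), 615--669.
\bibitem[BC]{BC} P. Bernard and G. Contreras, {\it A generic property of families of Lagrangian systems}, Ann. of Math. {\bf 167} (2008), 1099--1108.
\bibitem[BFN]{BFN} A. Bounemoura, B. Fayad and L. Niederman, {\it Double exponential stability for generic real-analytic elliptic equilibrium points}, arXiv:1509.00285.
\bibitem[Ch]{Ch} C.-Q. Cheng, {\it Arnold diffusion in nearly integrable Hamiltonian systems}, arXiv:1207.4016.
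\bibitem[CY]{CY} C.-Q. Cheng and J. Yan, {\it Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. {\bf 67} (2004), 457--517.
\bibitem[Do]{Do} R. Douady, {\it Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ecole Norm. Sup. {\bf 21} (1988), 1--46.
\bibitem[DL]{DL} R. Douady and P. Le Calvez, {\it Exemple de point fixe elliptique non topologiquement stable en dimension 4}, C. R. Acad. Sci. Paris {\bf 296} (1983), 895--898.
\bibitem[Fa]{Fa} A. Fathi, {\it Weak KAM Theorem in Lagrangian Dynamics}, lecture notes, 2008.
\bibitem[Fay]{Fay} B. Fayad, {\it Lyapunov unstable elliptic equilibria}, arXiv:1809.09059.
\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina and T. M.-Seara, {\it On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.
\bibitem[GK]{GK} M. Guardia and V. Kaloshin, {\it Orbits of nearly integrable systems accumulating to KAM tori}, arXiv:1412.7088.
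\bibitem[He]{He} G. A. Hedlund, {\it Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. {\bf 33} (1932), 719--739.
\bibitem[Ho]{Ho} H. Hopf, {\it \"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege}, Comment. Math. Helv. {\bf 9} (1937), 303--319.
\bibitem[KMV]{KMV} V. Kaloshin, J. N. Mather and E. Valdinoci, {\it Instability of resonant totally elliptic points of symplectic maps in dimension 4}, Ast\'erisque {\bf 297} (2004), 79--116.
\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, {\it A strong form of Arnold diffusion for two and a half degrees of freedom}, arXiv:1212.1150.
\bibitem[LC]{LC} X. Li and C.-Q. Cheng, {\it Connecting orbits of autonomous Lagrangian systems}, Nonlinearity {\bf 23} (2010), 119--141.
\bibitem[Ma1]{Ma1} J. N. Mather, {\it Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. {\bf 21} (1990), 59--70.
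\bibitem[Ma2]{Ma2} J. N. Mather, {\it Variational construction of connecting orbits}, Ann. Inst. Fourier {\bf 43} (1993), 1349--1386.
\bibitem[MVV]{MVV} K. Mulmuley, U. V. Vazirani and V. V. Vazirani, {\it Matching is as easy as matrix inversion}, Combinatorica {\bf 7} (1987), 105--113.
\end{thebibliography}
\end{document}
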